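\documentclass[11pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\title[Structure of strong shocks for the BGK model]{Structure of strong shock waves for the BGK model of the Boltzmann equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{definition}{Definition}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\cG}{\mathcal G}
\newcommand{\cS}{\mathcal S}
\newcommand{\cP}{\mathcal P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cL}{\mathcal L}
\newcommand{\cD}{\mathcal D}

\begin{document}
\allowdisplaybreaks
\begin{abstract}
Plane shock waves have been computed with the BGK model since 1962, but the description of their structure has remained formal or numerical. We prove that the BGK and ellipsoidal BGK models have a positive shock profile at every Mach number greater than one. We then determine the precursor of every such profile: ahead of the shock, the excess temperature is $\exp(-(a+o(1))|x|^{2/3})$, where $a$ is given explicitly in terms of a maximal temperature in the layer. Finally, we pass to infinite Mach number. The limiting distribution is a continuous function, so the Dirac mass predicted by Grad for hard spheres does not occur in the BGK model. For collision frequencies that vanish like a power of the temperature, the precursor of the limit is algebraic.
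\end{abstract}
\maketitle
\tableofcontents

\section{{\bf Introduction}}
A shock wave in a rarefied gas is a thin layer in which the velocity distribution is far from equilibrium. It is often described by the relaxation model of Bhatnagar, Gross and Krook \cite{BGK}, or by its ellipsoidal version \cite{Hol,ALPP}. In the frame of the shock, the problem reads
\begin{equation}\label{main}
v_1\partial_xf=\mu(\rho,T)\big(\cG(f)-f\big),\quad (x,v)\in\R\times\R^3,\qquad f(\pm\infty,v)=M_\pm(v).
\end{equation}
Here $M_\pm$ are Maxwellians related by the Rankine--Hugoniot conditions, and the collision frequency $\mu$ is positive and continuous on $(0,\infty)^2$. We write $v=(v_1,v_\perp)$, and all distributions in this paper depend on $v$ only through $v_1$ and $|v_\perp|$. The macroscopic fields are
\[
\rho=\int f\,dv,\quad \rho u=\int v_1f\,dv,\quad \rho T_1=\int(v_1-u)^2f\,dv,\quad 2\rho T_2=\int|v_\perp|^2f\,dv,
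\]
and $T=(T_1+2T_2)/3$. Given $-\frac12\le\nu<1$, we put $\theta_i=(1-\nu)T+\nu T_i$ and $U(f)=(\rho,u,\theta_1,\theta_2)$. Then $\cG(f)=G_{U(f)}$, where
\[
G_U(v)=\frac{\rho}{(2\pi)^{3/2}\theta_1^{1/2}\theta_2}\exp\Big(-\frac{(v_1-u)^2}{2\theta_1}-\frac{|v_\perp|^2}{2\theta_2}\Big).
\]
The BGK model is the case $\nu=0$, and $\nu=-\frac12$ gives the Prandtl number $\frac23$. For all these $\nu$,
\begin{equation}\label{cons}
\int(\cG(f)-f)(1,v,|v|^2)\,dv=0,\qquad D(f):=\int(f-\cG(f))\log f\,dv\ge0 .
\end{equation}

Problem \eqref{main} was solved numerically by Liepmann, Narasimha and Chahine \cite{LNC}; see \cite{Roo} for recent computations. We consider three questions about it.

The first is existence. Navier--Stokes profiles exist at every strength \cite{Gil}, whereas hyperbolic moment systems lose their smooth profiles beyond a critical Mach number \cite{BR}. Weak kinetic shocks have been constructed for the Boltzmann equation \cite{CN,LY,MZ}, for mixtures \cite{DLZ}, for the Landau equation \cite{ABN} and for an isentropic BGK model \cite{CHS}. The published results on strong shocks concern models such as the Broadwell system \cite{Caf} and kinetic approximations of a scalar conservation law \cite{Gol,CS}. The large-amplitude problem for gases is singled out as a basic open question in \cite{PZ,ABN}. For the steady BGK equation itself, large solutions are known on a bounded interval \cite{Uka}.

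The second question is the decay of the tails. Fast molecules travel far before they relax, and the formal analyses of weak BGK shocks by Lyubarskii \cite{Lyu} and Narasimha \cite{Nar} predict a decay slower than any exponential. Stretched exponential upper bounds appear in the weak shock theories \cite{CN,ABN,DLZ}. We know of no matching lower bound.

The third question is the limit of infinite Mach number. For hard spheres, Grad \cite{Grad} conjectured that the limit is the sum of a Dirac mass at the upstream velocity and a more regular function; see \cite{TAC} for numerical evidence. One may ask whether the relaxation models have a limit, and whether it has this form.

Our argument has parallels with the analysis by Russo, Santagati and Yun \cite{RSY} of the semi-Lagrangian scheme
\begin{equation}\label{scheme}
f^{n+1}=\frac{\kappa}{\kappa+\triangle t}\widetilde f^n+\frac{\triangle t}{\kappa+\triangle t}\mathcal M(\widetilde f^n),\qquad \widetilde f^n(x,v)=f^n(x-v_1\triangle t,v),
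\end{equation}
where $\mathcal M$ is the local Maxwellian and $\kappa$ is the relaxation time. There, the conservation laws give the parameters of the Maxwellian before the implicit step is solved. The step then becomes a convex combination along a characteristic, through which pointwise bounds can be passed. Two similar facts hold here, with space in place of time. The conserved fluxes give $\rho$ and $T_1$ as explicit functions of $u$, and a steady solution is a convex combination of the Gaussians met along a characteristic. The weighted estimates of \cite{RSY,PP} lose a fixed factor per relaxation time, which cannot be afforded on an infinite line. We replace them by a contraction for the transverse temperature and a sublinear bound for the density.

In this way we answer the three questions. To our knowledge, these are the first existence theorem for \eqref{main} and the first sharp stretched exponential law for a kinetic shock.

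Several ideas are borrowed. Constructing a travelling wave from long slabs is classical; see \cite{BNS} for the use of degree theory and \cite{Gol} for a kinetic model. Controlling slow molecules by the momentum flux and the entropy production is in the spirit of Arkeryd and Nouri \cite{AN}. The integral form of the equation was used in \cite{LNC}, the reduced distributions are those of Chu \cite{Chu}, and the formula for $T_1$ is due to Yen \cite{Yen}.

The plan is the following. Section 2 reformulates the problem, and Section 3 collects the known results that we use. The main theorems are stated in Section 4. Section 5 contains the a priori estimates, and Section 6 treats the problem in a slab. The proofs are completed in Section 7.

\section{{\bf Description of the shock problem}}
In the variable $y$ defined by $dy=\mu(\rho,T)dx$, the equation becomes
\begin{equation}\label{eq}
v_1\partial_yf=\cG(f)-f .
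\end{equation}
We work with \eqref{eq} and return to $x$ in Remark \ref{rem}. After a change of units, $M_-$ has density $1$, velocity $e=(1,0,0)$ and temperature
\[
\tau=\frac{3}{5\,\mathrm{Ma}^2}\in\Big(0,\frac35\Big),
\]
where $\mathrm{Ma}>1$ is the Mach number. The numbers
\begin{equation}\label{theta}
\theta_1=\frac{1+2\nu}{3}T_1+\frac{2-2\nu}{3}T_2,\qquad \theta_2=\frac{1-\nu}{3}T_1+\frac{2+\nu}{3}T_2
\end{equation}
are convex combinations of $T_1$ and $T_2$. With $c=c(\nu)>0$, they satisfy
\begin{equation}\label{compare}
\theta_1,\theta_2\le3T,\qquad \theta_1\ge cT_2,\qquad \theta_2\ge cT,\qquad \theta_1\ge cT\ \text{ if }\nu>-\tfrac12 .
\end{equation}

\subsection{{\bf Reformulation along characteristics}}
Iteration shows that a bounded steady state of \eqref{scheme} is an average of Maxwellians along the characteristic, with geometric weights. The continuous version of this average is
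\begin{equation}\label{S}
\cS G(y,v)=\int_0^\infty e^{-t}G(y-tv_1,v)\,dt=\int_{zv_1>0}\frac{e^{-z/v_1}}{|v_1|}G(y-z,v)\,dz ,
\end{equation}
where the second expression requires $v_1\neq0$. The function $f=\cS G$ solves $v_1\partial_yf=G-f$. Let $\cP=(0,\infty)\times\R\times(0,\infty)^2$, and define $\Lambda>1$ by
\begin{equation}\label{Lambda}
\Lambda\int_{v_1<0}v_1^2M_-\,dv=3 .
\end{equation}

\begin{definition}
Let $I=\R$ or $I=[-L,L]$. A solution on $I$ is a function $f=\cS G_U$, where $U:\R\to\cP$ is bounded, is continuous on $I$, and satisfies $U(y)=U(f(y))$ for $y\in I$. If $I=[-L,L]$, we also require that
\[
G_U=M_-\ \text{ for }y<-L,\qquad G_U=\lambda M_-\ \text{ for }y>L,
\]
with some $\lambda\in[1,\Lambda]$. The solution is regular if $U$ takes its values in a compact subset of $\cP$. A shock profile is a regular solution on $\R$ such that $\int|f(y)-M_\pm|(1+|v|)^3dv\to0$ as $y\to\pm\infty$.
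\end{definition}

In a slab, the incoming data are thus $M_-$ on the left and $\lambda M_-$ on the right. A regular solution satisfies
\begin{equation}\label{gauss}
ce^{-C|v|^2}\le f\le Ce^{-c|v|^2}
\end{equation}
with constants depending on the compact set. This justifies the moment and entropy identities below. On $\R$, a regular solution is continuous and solves \eqref{eq} pointwise.

\subsection{{\bf Conservation laws}}
By \eqref{cons}, the fluxes
\[
j=\int v_1f\,dv,\qquad P=\int v_1^2f\,dv,\qquad E=\int v_1|v|^2f\,dv
\]
are constant on $I$. If $j>0$ and $p=P/j$, then
\begin{equation}\label{yen}
\rho=\frac ju,\qquad T_1=u(p-u),\qquad \rho T_1=P-\frac{j^2}{\rho}.
\end{equation}
A Maxwellian satisfies in addition
\begin{equation}\label{RH}
E=j(u^2+5T)=5Pu-4ju^2 .
\end{equation}
Hence at most two Maxwellians have given fluxes. Those with $(j,P,E)=(1,1+\tau,1+5\tau)$ are $M_-$ and $M_+$, where
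\[
u_+=\frac1{\rho_+}=\frac{1+5\tau}{4},\qquad T_+=\frac{(1+5\tau)(3-\tau)}{16}>\tau .
\]
At $M_\pm$ we have $5P-8ju=\pm(3-5\tau)\ne0$. So $(j,P,E)$ are smooth local coordinates on the set of Maxwellians near $M_\pm$.

We shall use the two entropy fluxes
\[
\Psi[f]=\int v_1f\log f\,dv,\qquad \Phi[f]=\int v_1\Big(f\log\frac f{M_-}-f+M_-\Big)dv .
\]
Along a regular solution, $\Psi'=\Phi'=-D(f)$ on $I$.

\subsection{{\bf Notation}}
\begin{itemize}
\item $c$ and $C$ are positive constants which may change from line to line.
\item $\|f\|=\int|f|(1+|v|)^3dv$ and $y_\pm=\max\{\pm y,0\}$.
\item We write $s$ for $v_1$ in the reduced distributions
\[
g=\int f\,dv_\perp,\qquad h=\frac12\int|v_\perp|^2f\,dv_\perp,\qquad \gamma=\frac{\rho}{\sqrt{2\pi\theta_1}}e^{-(s-u)^2/2\theta_1}.
\]
Thus $g=\cS\gamma$ and $h=\cS(\theta_2\gamma)$. Outside $I$, the letters $\rho,u,\theta_i$ denote the components of $U$.
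\item $a(\theta)=\frac32\theta^{-1/3}$ and $\omega_a(z)=\exp(a|z|^{2/3})$. Note that $\omega_a(z+z')\le\omega_a(z)\omega_a(z')$.
\end{itemize}

\section{{\bf Known results}}
We first recall the $H$-theorem, with its short proof, since we need its quantitative form. Let $\Gamma=G_{(\rho,u,T_1,T_2)}$ and
\[
D_0(f)=\int\Big(f\log\frac f\Gamma-f+\Gamma\Big)dv+\frac\rho2\log\frac{\theta_1\theta_2^2}{T_1T_2^2}.
\]
\begin{lemma}\label{H}\emph{\cite{ALPP}}
Both terms of $D_0(f)$ are nonnegative, and $D_0(f)=0$ only if $f$ is a Maxwellian. If $f$ satisfies \eqref{gauss}, then $D(f)\ge D_0(f)$.
\end{lemma}
\begin{proof}
The weighted arithmetic-geometric mean inequality in \eqref{theta} gives $\theta_1\theta_2^2\ge T_1T_2^2$, with equality only if $T_1=T_2$. This proves the first sentence. The second follows from $\int f\log\Gamma=\int\Gamma\log\Gamma$ and $\int\cG\log f\le\int\cG\log\cG$.
\end{proof}

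Differentiating the Gaussian at a Maxwellian $M$ gives the familiar formula
\begin{equation}\label{lin}
\cG'(M)=\Pi_0+\nu\Pi_1 .
\end{equation}
Here $\Pi_0$ and $\Pi_1$ are the orthogonal projections in $L^2(dv/M)$ onto the mutually orthogonal spaces spanned by $\{M,v_1M,|v|^2M\}$ and by $(2(v_1-u)^2-|v_\perp|^2)M$.

We use the standard properties of the Leray--Schauder degree, including the following one.
\begin{theorem}\label{LS}\emph{\cite{LS}}
Let $X$ be a Banach space, let $\Omega$ be bounded and relatively open in $[\lambda_0,\lambda_1]\times X$, and let $\mathcal T:\overline\Omega\to X$ be continuous and compact. If $\mathcal T(\lambda,U)\ne U$ on the relative boundary of $\Omega$, then $\deg(\mathrm{Id}-\mathcal T(\lambda,\cdot),\Omega_\lambda,0)$ does not depend on $\lambda$, where $\Omega_\lambda$ is the slice of $\Omega$ at $\lambda$.
\end{theorem}

The last result is Wiener's lemma for a weight of subexponential growth.
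\begin{theorem}\label{wiener}\emph{\cite{GRS}}
For $a>0$, let $\mathcal W_a$ be the convolution algebra of measures $b\delta_0+k(z)dz$ on $\R$ with $\int|k|\omega_a\,dz<\infty$. If $b\ne0$ and $b+\widehat k(\xi)\ne0$ for all real $\xi$, then this measure is invertible in $\mathcal W_a$.
\end{theorem}

\section{{\bf Main results}}
For a solution on $\R$, we put
\[
\theta_*=\sup_y\theta_1(y),\qquad a_*=\tfrac32\,\theta_*^{-1/3}.
\]
In the BGK model, $\theta_*$ is the supremum of the temperature.

\begin{theorem}\label{T1}
Let $-\frac12\le\nu<1$. For every $\tau\in(0,\frac35)$, that is, for every Mach number greater than one, there exists a shock profile. Every shock profile satisfies $T_1,T_2\le(1+\tau)^2/4$.
\end{theorem}

\begin{theorem}\label{T2}
Let $-\frac12\le\nu<1$ and $0<\tau<\frac35$, and let $f$ be any shock profile. Then $T(y)>\tau$ for all sufficiently negative $y$, and
\[
\lim_{y\to-\infty}\frac{\log(T(y)-\tau)}{|y|^{2/3}}=\lim_{y\to-\infty}\frac{\log\|f(y)-M_-\|}{|y|^{2/3}}=-a_*,\qquad
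\lim_{y\to-\infty}\frac{\rho(y)-1}{T(y)-\tau}=\frac1{1-\tau}.
\]
Behind the shock, $\|f(y)-M_+\|\le C_ae^{-ay^{2/3}}$ for $y\ge0$ and every $a<a_*$.
\end{theorem}

\begin{theorem}\label{T3}
Let $-\frac12<\nu<1$, and let $f_n$ be any shock profiles with $\tau_n\to0$. Translate them so that $y=0$ is the first point at which the density equals $2$. Then a subsequence converges, pointwise and in $\|\cdot\|$ for each $y$, to a solution $f$ on $\R$ which is positive and continuous on $\R\times\R^3$. As $y\to+\infty$, $f(y)$ tends in $\|\cdot\|$ to the Maxwellian with $(\rho,u,T)=(4,\frac14,\frac3{16})$. As $y\to-\infty$,
\[
\rho(y)\to1,\qquad \int|v-e|^2f(y,v)\,dv\to0,\qquad \frac{\log T(y)}{|y|^{2/3}}\to-a_* .
\]
\end{theorem}

\begin{remark}\label{rem}
1. Along a shock profile, $\mu(\rho,T)$ is bounded above and below. So $x=\int_0^ydy'/\mu$ turns the profile into a solution of \eqref{main}, and
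\[
\log(T-\tau)\sim-\tfrac32\,\theta_*^{-1/3}\big(\mu(1,\tau)|x|\big)^{2/3}\qquad(x\to-\infty).
\]
In particular, no profile decays exponentially, however weak the shock.\newline
2. We have $T_+\le\theta_*\le(1+\tau)^2/4\le\frac43T_+$. The end states therefore determine $a_*$ up to a factor $(4/3)^{1/3}$.\newline
3. The limit in Theorem \ref{T3} has no Dirac mass at any point, although it tends to one at $-\infty$. If $\mu=\rho^\alpha T^\beta$ with $\beta>0$, then $\log|x|\sim\beta a_*|y|^{2/3}$. Hence $T=|x|^{-1/\beta+o(1)}$ as $x\to-\infty$.\newline
4. We do not prove uniqueness or stability of the profiles, nor a lower bound for the downstream tail. The endpoint $\nu=-\frac12$ is not covered by Theorem \ref{T3}.
\end{remark}

\section{{\bf Basic estimates}}
In Lemmas \ref{Ltemp}--\ref{Ldens}, $f$ is a regular solution on $I$ with
\begin{equation}\label{flux}
\tfrac12\le j\le2,\qquad \tfrac12\le P\le 2,\qquad E\ge\tfrac12 .
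\end{equation}
The constants depend only on $\nu$ if $I=\R$, and on $\nu$ and $\tau$ if $I$ is a slab. They do not depend on $L$ or on the constants in \eqref{gauss}.

\begin{lemma}\label{Ltemp}
Let $\bar\theta=p^2/4$ if $I=\R$, and $\bar\theta=\max\{\tau,p^2/4\}$ otherwise. On $I$ we have
\[
\rho\ge\tfrac18,\qquad 0<u\le4,\qquad T_1,T_2,\theta_1,\theta_2\le\bar\theta\le4,\qquad T_2\ge\inf_\R\theta_2 .
\]
Moreover, $\int|v_\perp|^kf\,dv_\perp\le C_kg$ for $k\ge0$.
\end{lemma}
\begin{proof}
The bounds on $\rho$, $u$ and $T_1$ follow from \eqref{yen}. Put $S=\sup_\R\theta_2<\infty$. Since $h=\cS(\theta_2\gamma)$ and $g=\cS\gamma$, we have $(\inf\theta_2)g\le h\le Sg$. Integration in $s$ gives $\inf\theta_2\le T_2\le S$. By \eqref{theta},
\[
\theta_2\le\frac{1-\nu}3\,\frac{p^2}4+\frac{2+\nu}3S\quad\text{on }I,
\]
while $\theta_2=\tau$ outside $I$. As $(2+\nu)/3<1$, this forces $S\le\bar\theta$. The bounds on $T_2$ and $\theta_1$ follow. The last inequality holds for each Gaussian $G_{U(y)}$ and is preserved by $\cS$.
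\end{proof}

\begin{lemma}\label{Lmom}
On $I$ we have $\int v_1^2|v|^2f\,dv\le C$.
\end{lemma}
\begin{proof}
Let $m(y)=\int s^2\gamma\,ds=\rho(u^2+\theta_1)$. Since $u$ and $\theta_1$ are bounded,
\[
\int|s|^k\gamma\,ds\le C_k\rho(u^2+\theta_1)^{k/2}\le C_km\qquad(k\ge2).
\]
Put $\phi(s)=\min\{s^2,1\}$. The Cauchy--Schwarz inequality gives
\[
m^2\le\int\phi\gamma\,ds\int(s^2+s^4)\gamma\,ds,
\]
so that $m\le C\int\phi\gamma\,ds$. Multiply $\gamma=g+s\partial_yg$ by $\phi$, and note that $\phi\le s^2$ and $|s|\phi\le s^2$. For an interval $J\subset I$ of length at most one, we obtain $\int_J\int\phi\gamma\,ds\,dy\le3P$. Outside $I$ we have $m\le2\Lambda$. Hence $\int_Jm\,dy\le C$ for every unit interval $J\subset\R$.

Now use \eqref{S} and
\begin{equation}\label{decay}
e^{-|z|/|s|}\le C\frac{1+s^2}{1+z^2}
\end{equation}
to get
\[
\int s^4g(y,s)\,ds\le C\int_\R\frac{m(y-z)}{1+z^2}\,dz\le C .
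\]
Finally, $\int v_1^2|v_\perp|^2f\,dv\le CP$ by Lemma \ref{Ltemp}.
\end{proof}

The next lemma says that a dense gas cannot carry the prescribed fluxes without producing much entropy.
\begin{lemma}\label{Ldense}
There are $\rho_1\ge2$ and $c>0$ such that $D(f)\ge c\rho$ at all points of $I$ where $\rho\ge\rho_1$.
\end{lemma}
\begin{proof}
By \eqref{compare}, $\theta_1\theta_2^2\ge cT_2^3$. So there is a constant $K$ such that the second term of $D_0$ is at least $\rho$ whenever $T_2\ge KT_1$.

Suppose that $T_2<KT_1$. By \eqref{yen}, $T_1$, $T_2$ and $u$ are all at most $C/\rho$. Hence $\int\Gamma e^{2b\rho|v|^2}dv\le C\rho$ for a small constant $b>0$. Let $r=\rho^{-1/3}$ and $\phi=b\rho|v|^2\mathbf 1_{|v|>r}$. Young's inequality
\[
f\log\frac f\Gamma-f+\Gamma\ge f\phi-\Gamma(e^\phi-1)
\]
and Lemma \ref{H} yield
\begin{equation}\label{young}
D(f)\ge b\rho\int_{|v|>r}|v|^2f\,dv-C\rho\, e^{-b\rho^{1/3}} .
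\end{equation}
On the other hand, Lemma \ref{Lmom} and the Cauchy--Schwarz inequality give
\[
\frac12\le E\le r^2\sqrt{\rho P}+C\Big(\int_{|v|>r}|v|^2f\,dv\Big)^{1/2}.
\]
Since $r^2\sqrt\rho=\rho^{-1/6}$, the integral in \eqref{young} is bounded below when $\rho$ is large.
\end{proof}

\begin{lemma}\label{Ldens}
Let $R=\max\{2,\sup_I\rho\}$, $A=\{y\in I:\rho>2\}$ and $\cD=\int_AD(f)\,dy$. Suppose that $\theta_1\ge c_1/R$ on $A$. Then, with $C$ depending also on $c_1$,
\begin{equation}\label{Rbound}
g\le CR^{3/2}\ \text{ for }|s|\le\tfrac18,\qquad R^{1/2}\le C(1+\cD)\log R .
\end{equation}
\end{lemma}
\begin{proof}
Let $|s|\le\frac18$. For $y\notin A$, the density is bounded and $u\ge\frac14$, so $\gamma\le C\rho/|s-u|\le C$. For $y\in A$ we have $\gamma\le CR^{1/2}\rho$. Thus
\[
\gamma(y,s)\le CR^{1/2}(1+b(y)),\qquad b=\rho\,\mathbf 1_{I\cap\{\rho>\rho_1\}} .
\]
Here $b\le R$, and $\int b\,dy\le C\cD$ by Lemma \ref{Ldense}. The two expressions in \eqref{S} give
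\[
g(y,s)\le CR^{1/2}\Big(1+\min\Big\{R,\frac{\cD}{|s|}\Big\}\Big).
\]
This proves the first bound. Splitting the integral at $|s|=1/R$, we also find that on $I$
\[
\rho(y)\le64P+\int_{|s|\le1/8}g\,ds\le CR^{1/2}(1+\cD)\log R .
\]
Taking the supremum proves the second bound.
\end{proof}

We end the section with two compactness statements. They allow the temperature to degenerate at infinity.
\begin{lemma}\label{Lcomp}
Let $f_n=\cS G_{U_n}$ be translates of solutions, on intervals which exhaust $\R$. Suppose that, for some $B$ and all $n$ and $y$,
\begin{equation}\label{hyp}
B^{-1}\le\rho_n\le B,\qquad |u_n|\le B,\qquad B^{-1}e^{-B|y|^{2/3}}\le\theta_{i,n}(y)\le B .
\end{equation}
Then a subsequence converges to a positive continuous solution $f=\cS G_U$ on $\R$. The convergence holds pointwise and in $\|\cdot\|$ for each $y$, and $U_n\to U$ locally uniformly. Moreover, $D_0(f(y))\le\liminf D_0(f_n(y))$.
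\end{lemma}
\begin{proof}
For $|v_1|\ge B+1$, the inequality $\theta_1\le C\theta_2$ gives $G_{U_n}\le Ce^{-c|v|^2}$. For $|v_1|\le B+1$ and $|y|\le Y$, we have
\[
G_{U_n}(y-tv_1,v)\le C_Ye^{Ct^{2/3}}e^{-c|v|^2}.
\]
So the first integrand in \eqref{S} is at most $C_Ye^{-t/2}e^{-c|v|^2}$. Consequently $f_n+|v_1\partial_yf_n|\le C_Ye^{-c|v|^2}$ for $|y|\le Y$. Separating the velocities with $|v_1|\le\eta$, we obtain
\begin{equation}\label{equi}
\|f_n(y)-f_n(y')\|\le C_Y\big(\eta+|y-y'|/\eta\big)\qquad(\eta>0,\ |y|,|y'|\le Y).
\end{equation}
Thus $U_n=U(f_n)$ is locally equicontinuous, and a subsequence converges locally uniformly. Dominated convergence gives the assertions about $f$. The last one follows from Fatou's lemma.
\end{proof}

\begin{lemma}\label{Lend}
Let $f$ be a solution on $\R$ which satisfies \eqref{hyp} and has $j>0$. Suppose that, on one of the half-lines $\pm y\ge0$, the functions $\theta_1,\theta_2$ have a positive lower bound and $D_0(f)$ is integrable. Then, at that end, $f(y)$ converges in $\|\cdot\|$ to a Maxwellian with the same fluxes as $f$.
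\end{lemma}
\begin{proof}
Let $y_n$ tend to the end in question. Lemma \ref{Lcomp} applies to $f(\cdot+y_n)$, and any limit has $D_0=0$ almost everywhere. By Lemma \ref{H} and continuity, its value at $y=0$ is a Maxwellian with the fluxes of $f$. There are at most two such Maxwellians. Since $y\mapsto f(y)$ is continuous, it converges to one of them.
\end{proof}

\section{{\bf The problem in a slab}}
In this section $\tau\in(0,\frac35)$ is fixed. We raise the incoming density on the right until the solution departs from $M_-$ by a prescribed amount in the interior. The assumption that $M_-$ is supersonic enters through the following lemma.

\begin{lemma}\label{Ldelta}
There is $\delta\in(0,\|M_+-M_-\|)$ such that every $f\ge0$ with $\|f-M_-\|\le\delta$ has the following properties.
\begin{enumerate}
\item Its fluxes satisfy \eqref{flux} and $E-P^2/j\ge\tau$.
\item If $f$ is a Maxwellian different from $M_-$, then $\Phi[f]>0$.
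\end{enumerate}
\end{lemma}
\begin{proof}
At $M_-$ we have $E-P^2/j=3\tau-\tau^2>\tau$, so (1) holds by continuity. For the Maxwellian $N$ with $(\rho,u,T)=(1+\alpha,1+\sqrt\tau\beta,\tau(1+\zeta))$, Taylor expansion gives
\[
2\Phi[N]=\alpha^2+\beta^2+\tfrac32\zeta^2+2\sqrt\tau\,\beta(\alpha+\zeta)+O(|(\alpha,\beta,\zeta)|^3).
\]
Since $(\alpha+\zeta)^2\le\frac53(\alpha^2+\frac32\zeta^2)$ and $\frac53\tau<1$, the quadratic part is positive definite.
\end{proof}

For a function on $[-L,L]\times\R^3$, we put
\[
d(f)=\max_{-L/2\le y\le0}\|f(y)-M_-\| .
\]
\begin{proposition}\label{Papriori}
There are a compact set $\mathcal K\subset\cP$ and a constant $C$, independent of $L$ and $\lambda$, such that every regular solution on $I=[-L,L]$ with $d(f)\le\delta$ satisfies
\[
U(\R)\subset\mathcal K,\qquad \int_ID(f)\,dy\le C,\qquad \Phi[f(y)]\le0\ \text{ on }I .
\]
\end{proposition}
\begin{proof}
The factor multiplying $v_1$ in $\Phi$ is nonnegative. The incoming data therefore give
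\[
\Phi[f(-L)]\le0,\qquad \Phi[f(L)]\ge-(\lambda\log\lambda-\lambda+1)\int_{v_1<0}|v_1|M_-\,dv\ge-C .
\]
Since $\Phi'=-D$, the last two assertions follow.

The fluxes are constant, so Lemma \ref{Ldelta}(1) holds on all of $I$. By Lemmas \ref{Ltemp} and \ref{Lmom},
\[
\tau\le E-\frac{P^2}j\le E-2uP+u^2j=\int v_1|v-ue|^2f\,dv\le C(\rho T)^{1/2}.
\]
Thus $T\ge c/R$ on $I$, and $\theta_2\ge c/R$ on $\R$. Lemma \ref{Ltemp} and \eqref{compare} then give $\theta_1\ge cT_2\ge c/R$ on $I$. By Lemma \ref{Ldens}, $R^{1/2}\le C\log R$. Hence $R\le C$ and $\theta_1,\theta_2\ge c$. The remaining bounds are in Lemma \ref{Ltemp}.
\end{proof}

\begin{proposition}\label{Pslab}
For every $L\ge1$, there is a regular solution on $I=[-L,L]$ with $d(f)=\delta$.
\end{proposition}
\begin{proof}
Choose an open box which contains $\mathcal K$ and $U(M_-)$ and has compact closure in $\cP$. Let $\mathcal O\subset C(I;\R^4)$ be the open set of functions with values in this box. For $\sigma\in[0,1]$, $\lambda\in[1,\Lambda]$ and $U\in\overline{\mathcal O}$, define
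\[
G=\begin{cases}M_-,&y<-L,\\ \sigma G_{U(y)}+(1-\sigma)M_-,&y\in I,\\ \lambda M_-,&y>L,\end{cases}
\qquad f=\cS G,\qquad \mathcal T(\sigma,\lambda,U)=U(f)|_I .
\]
These functions $f$ satisfy \eqref{gauss} and \eqref{equi} uniformly. By dominated convergence and the Arzel\`a--Ascoli theorem, $\mathcal T$ is continuous and compact, and $d(f)$ is continuous in $(\sigma,\lambda,U)$.

First let $\lambda=1$. At a fixed point,
\[
\Phi'=-\sigma D(f)-(1-\sigma)\int(f-M_-)\log\frac f{M_-}\,dv,\qquad \Phi[f(-L)]\le0\le\Phi[f(L)] .
\]
Both terms of $\Phi'$ must vanish. If $\sigma<1$, this gives $f=M_-$. If $\sigma=1$, then $f(y)$ is a Maxwellian for each $y$, so $v_1\partial_yf=0$ and again $f=M_-$. The map $\mathcal T(0,1,\cdot)$ is constant, with value $U(M_-)\in\mathcal O$. Hence $\mathrm{Id}-\mathcal T(1,1,\cdot)$ has degree one on $\mathcal O$, and $U(M_-)$ is its only zero.

Now let $\sigma=1$ and
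\[
\Omega=\{(\lambda,U)\in[1,\Lambda]\times\mathcal O:\ d(f)<\delta\}.
\]
By excision, the degree on $\Omega_1$ is one. For $\lambda=\Lambda$, a fixed point has $P\ge3$ by \eqref{Lambda}, which is incompatible with $d(f)\le\delta$. So the degree on $\Omega_\Lambda$ is zero. By Theorem \ref{LS}, there is a fixed point on the relative boundary of $\Omega$. It satisfies $d(f)\le\delta$, so $U\in\mathcal O$ by Proposition \ref{Papriori}. As it is not in $\Omega$, we conclude that $d(f)=\delta$.
\end{proof}

\section{{\bf Proof of the main results}}
We prepare the study of the tails with three lemmas. The exponent $\frac23$ comes from the identity
\begin{equation}\label{saddle}
\min_{s>0}\Big(\frac ts+\frac{s^2}{2\theta}\Big)=a(\theta)t^{2/3}\qquad(t>0),
\end{equation}
where the minimum is attained at $s=(\theta t)^{1/3}$. Put
\[
k_\theta(z)=\int_0^\infty\frac{(1+s)^3}{s}\exp\Big(-\frac{|z|}s-\frac{s^2}{2\theta}\Big)ds .
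\]

\begin{lemma}\label{Lker}
If $0<a<a(\theta)$, then $\int k_\theta\,\omega_a\,dz<\infty$. For each $n\ge0$,
\[
\log\int_0^\infty s^n\exp\Big(-\frac ts-\frac{s^2}{2\theta}\Big)ds\sim-a(\theta)t^{2/3}\qquad(t\to\infty).
\]
\end{lemma}
\begin{proof}
Write $a=(1-\varepsilon)a(\theta)$. By \eqref{saddle},
\[
\omega_a(t)\,e^{-t/s-s^2/2\theta}\le e^{-\varepsilon t/s-\varepsilon s^2/2\theta}.
\]
This proves the first assertion and the upper bound in the second. For the lower bound, integrate over a unit interval starting at $(\theta t)^{1/3}$.
\end{proof}

\begin{lemma}\label{Lboot}
Let $m$ be a nonnegative measure with $\int\omega_a\,dm<\infty$. Let $W>0$ be continuous, bounded on $[0,\infty)$, and such that
\begin{equation}\label{moderate}
W(y)\le C\omega_a(z)W(y-z)\qquad(y,z\in\R).
\end{equation}
Suppose that $w\ge0$ is bounded, tends to zero at $-\infty$, and satisfies $w\le m*w^2+C/W$. Then $Ww$ is bounded.
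\end{lemma}
\begin{proof}
The weights $W_n=\min\{W,n\}$ satisfy \eqref{moderate} uniformly in $n$. So the finite numbers $S_n=\sup W_nw$ obey $S_n\le C_0\sup W_nw^2+C$. Choose $Y$ such that $C_0w\le\frac12$ on $(-\infty,-Y]$. Since $Ww^2$ is bounded on $[-Y,\infty)$, we get $S_n\le\frac12S_n+C$ with $C$ independent of $n$.
\end{proof}

Next we linearize at $M=M_-$ or $M=M_+$. Let
\[
\chi=(1,v_1,v_1^2,|v_\perp|^2),\qquad \varphi=(v_1,v_1^2,v_1|v|^2),\qquad w=\int\chi(f-M)\,dv .
\]
The Gaussian $\cG(f)$ is a smooth function of $w\in\R^4$ near $0$. Denote its derivative at $0$ by $\cL$. If $\theta$ exceeds the temperature of $M$, then for small $w$
\begin{equation}\label{taylor}
|\cL w|\le C|w|e^{-|v|^2/2\theta},\qquad |\cG(f)-M-\cL w|\le C|w|^2e^{-|v|^2/2\theta}.
\end{equation}
For a bounded function $w:\R\to\R^4$, define the $\R^7$-valued function
\[
\cA w=\Big(w-\int\chi\,\cS(\cL w)\,dv,\ \int\varphi\,\cS(\cL w)\,dv\Big).
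\]
By \eqref{S}, \eqref{taylor} and Lemma \ref{Lker}, $\cA$ is convolution with a $7\times4$ matrix whose entries are in $\mathcal W_a$ for $0<a<a(\theta)$.

\begin{lemma}\label{Linv}
For such $a$, there is a $4\times7$ matrix $\cB$ with entries in $\mathcal W_a$ such that $\cB*\cA w=w$ for all bounded $w$.
\end{lemma}
\begin{proof}
The symbol of $\cA$ is
\[
\widehat\cA(\xi)w=\Big(w-\int\chi Z\,dv,\ \int\varphi Z\,dv\Big),\qquad Z=\frac{\cL w}{1+i\xi v_1}.
\]
Suppose that it vanishes for some $\xi\in\R$ and $w\in\mathbb C^4$. Then $w=\int\chi Z\,dv$, and \eqref{lin} gives
\[
(1+i\xi v_1)Z=\Pi_0Z+\nu\Pi_1Z .
\]
Take the real part of the scalar product with $Z$ in $L^2(dv/M)$. Since $\nu<1$, we find $Z=\Pi_0Z$, and hence $\xi v_1Z=0$. If $\xi\ne0$, then $Z=0$. If $\xi=0$, then $Z$ is tangent to the set of Maxwellians and has zero fluxes. As the fluxes are local coordinates on that set, again $Z=0$. In both cases $w=0$.

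Thus $\widehat\cA(\xi)$ is injective for every real $\xi$, and it tends to $(\mathrm{Id},0)$ at infinity. By Theorem \ref{wiener}, $\det(\widehat\cA^*\widehat\cA)$ is the symbol of an invertible element of $\mathcal W_a$. We take $\widehat\cB=(\widehat\cA^*\widehat\cA)^{-1}\widehat\cA^*$.
\end{proof}

\subsection{{\bf Proof of Theorem \ref{T1}}}
Let $f_L$ be given by Proposition \ref{Pslab}, and let $L\to\infty$. By Proposition \ref{Papriori}, Lemma \ref{Lcomp} applies to the translates of $f_L$ by any points of $[-L/2,0]$.

We first identify the fluxes. There are $\xi_L\in[-L/2,0]$ with $D(f_L(\xi_L))\le C/L$. Along a subsequence, $f_L(\xi_L)$ converges to a function $N$ with
\[
D_0(N)=0,\qquad \|N-M_-\|\le\delta,\qquad \Phi[N]\le0 .
\]
Lemmas \ref{H} and \ref{Ldelta} show that $N=M_-$. So the fluxes of $f_L$ tend to those of $M_-$.

Next, translate $f_L$ by a point at which the maximum $d(f_L)$ is attained. A further subsequence converges to a regular solution $f$ on $\R$. It has the fluxes of $M_-$ and satisfies
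\[
\|f(0)-M_-\|=\delta,\qquad \Phi[f]\le0,\qquad \int_\R D_0(f)\,dy<\infty .
\]
By Lemma \ref{Lend}, the limits $f(\pm\infty)$ exist and belong to $\{M_-,M_+\}$. Since $f(0)$ is neither $M_-$ nor $M_+$, it is not a Maxwellian. Hence $D(f)>0$ near $y=0$, and
\[
\Phi[f(+\infty)]<\Phi[f(-\infty)]\le0=\Phi[M_-].
\]
It follows that $f(+\infty)=M_+$ and $f(-\infty)=M_-$. The temperature bound is contained in Lemma \ref{Ltemp}. \qed

\subsection{{\bf Proof of Theorem \ref{T2}}}
We begin with $M=M_-$. Since $\theta_*\ge T_+>\tau$, we can fix
\[
\tau<\theta<\theta_*,\qquad a_*<a<a(\theta).
\]
After a translation, we may assume that \eqref{taylor} holds and $\theta_1<\theta$ for $y\le0$. Put $\widetilde w=w\mathbf 1_{y<0}$. For $y<0$, formula \eqref{S} gives
\begin{equation}\label{split}
f-M_-=\cS(\cL\widetilde w)+\cS N+f^\sharp,\qquad f^\sharp=\mathbf 1_{v_1<0}\,e^{-|y|/|v_1|}\big(f(0,v)-M_-\big),
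\end{equation}
where $|N|\le C|\widetilde w|^2e^{-|v|^2/2\theta}$. The fluxes of $f-M_-$ vanish. Taking moments in \eqref{split}, we therefore obtain
\begin{equation}\label{Aw}
\cA\widetilde w=n+r,\qquad |n|\le Ck_\theta*|\widetilde w|^2,
\end{equation}
with $r=(\int\chi f^\sharp dv,-\int\varphi f^\sharp dv)$ for $y<0$. For $y\ge0$ we set $n=0$ and $r=\cA\widetilde w$, which is bounded.

(i) The source term. Define
\[
q(t)=\int_{-\infty}^0|s|^3e^{-t/|s|}g(0,s)\,ds\qquad(t\ge0).
\]
For every $\theta'>\theta_*$ we have $\gamma\le Ce^{-s^2/2\theta'}$ on $\R$. For every $\theta'\in(\theta,\theta_*)$ we have $\gamma\ge ce^{-s^2/2\theta'}$ on some interval in $\{y>0\}$. Hence \eqref{S} gives $\log g(0,s)\sim-s^2/2\theta_*$ as $s\to-\infty$. By Lemma \ref{Lker},
\begin{equation}\label{q}
\log q(t)\sim-a_*t^{2/3}.
\end{equation}
The velocities with $|s|\le S$ contribute $O(e^{-t/S})=o(q(t))$ to $q(t)$ and to each moment of $f^\sharp(-t)$. Since $S$ is arbitrary, $q(t+z)/q(t)\to1$ for each fixed $z$, and the moments of degree less than three in $v_1$ are $o(q)$. Here we have used the last assertion of Lemma \ref{Ltemp}. The contribution of $M_-$ to $f^\sharp$ is $O(1/\omega_a)=o(q)$. With $\mathbf e=(0,\dots,0,1)\in\R^7$, we conclude that
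\begin{equation}\label{r}
r(y)=q(|y|)\big(\mathbf e+o(1)\big),\qquad \|f^\sharp(y)\|\le Cq(|y|)\qquad(y\to-\infty).
\end{equation}

(ii) The upper bound. The function $q$ is decreasing, and it is log-convex by H\"older's inequality. By \eqref{q} and $a>a_*$,
\[
\frac{q(t+z)}{q(t)}\ge\frac{q(z)}{q(0)}\ge\frac c{\omega_a(z)}\qquad(t,z\ge0).
\]
So $W(y)=1/q(y_-)$ satisfies \eqref{moderate}, and $W|r|$ is bounded. Lemma \ref{Linv} and \eqref{Aw} give
\[
\widetilde w=\cB*n+\cB*r,\qquad |\widetilde w|\le m*|\widetilde w|^2+C/W,\qquad m=C|\cB|*k_\theta .
\]
By Lemma \ref{Lboot}, $|\widetilde w|\le C/W$. Then \eqref{split} and \eqref{r} yield $\|f(y)-M_-\|\le Cq(|y|)$ for $y<0$.

(iii) The leading term. Let $y\to-\infty$. For fixed $z$, we have
\[
W(y)|\widetilde w(y-z)|^2\to0,\qquad W(y)r(y-z)\to\mathbf e .
\]
Both expressions are bounded by $C\omega_a(z)$. By dominated convergence,
\[
\frac{w(y)}{q(|y|)}\to\widehat\cB(0)\mathbf e .
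\]
Let $Z_0$ be the derivative at $M_-$ of the Maxwellian with respect to $E$, with $j$ and $P$ fixed. Put $w_0=\int\chi Z_0\,dv$. Then $\cL w_0=Z_0$ and $\widehat\cA(0)w_0=\mathbf e$, so that $\widehat\cB(0)\mathbf e=w_0$. Differentiating \eqref{yen} and \eqref{RH}, we arrive at
\[
(\rho-1,\ u-1,\ T-\tau)=\frac{q(|y|)}{3-5\tau}\big((1,\,-1,\,1-\tau)+o(1)\big).
\]
In particular, $\|f-M_-\|\ge|\rho-1|\ge cq(|y|)$ for large $|y|$. Together with \eqref{q}, this proves the assertions at $-\infty$.

(iv) The downstream tail. Given $0<a<a_*$, choose $\theta>\theta_*$ with $a<a(\theta)$, and take $M=M_+$. Translate so that \eqref{taylor} holds for $y\ge0$. Then \eqref{split} and \eqref{Aw} hold with the two half-lines exchanged, where now
\[
\widetilde w=w\mathbf 1_{y>0},\qquad f^\sharp=\mathbf 1_{v_1>0}\,e^{-y/v_1}\big(f(0,v)-M_+\big).
\]
Since $g(0,s)\le Ce^{-s^2/2\theta}$, Lemma \ref{Lker} gives $\|f^\sharp(y)\|\le C/\omega_a(y)$. We apply Lemma \ref{Linv}, and then Lemma \ref{Lboot} with $y$ reversed and $W(y)=\omega_a(y_+)$. As in (ii), we obtain $\|f(y)-M_+\|\le C/\omega_a(y)$. \qed

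\subsection{{\bf Proof of Theorem \ref{T3}}}
In steps (i)--(iii), $f$ is one of the profiles $f_n$, with $\tau<\frac15$, so that $\rho_+>2$. The constants do not depend on $n$. The total entropy production is not bounded uniformly in $n$, so we estimate only the part produced behind a given point.

Since $\nu>-\frac12$, both $\theta_1$ and $\theta_2$ are comparable with $T$. Where $\rho>2$, \eqref{yen} gives $\rho T_1\ge\frac12$. Therefore Lemma \ref{Ldens} applies, with $c_1$ depending only on $\nu$.

Let $y_0\le0$ be a point with $\rho(y_0)\ge1+\varepsilon$, where $0<\varepsilon\le1$. Recall that $\rho\le2$ on $(-\infty,0]$. The constants in (i)--(iii) may depend on $\varepsilon$, but not on $y_0$.

(i) A lower bound for $T$ ahead of $y_0$. We use \eqref{Rbound} for $|s|\le\eta\le\frac18$, and $s\partial_yg=\gamma-g$ for $|s|>\eta$. This gives
\[
|\rho(y_0-z)-\rho(y_0)|\le CR^{3/2}\eta+4z/\eta\qquad(z\ge0).
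\]
Hence $\rho\ge1+\varepsilon/2$ on $[y_0-\ell,y_0]$, with $\ell=cR^{-3/2}$. On this interval \eqref{yen} gives $T\ge c$, and thus $\gamma\ge ce^{-Cs^2}$. For $z\ge\ell$, formula \eqref{S} yields
\[
3\rho T(y_0-z)\ge\int_{s<0}s^2g(y_0-z,s)\,ds\ge c\ell\int_0^\infty s\,e^{-z/s-Cs^2}ds .
\]
By Lemma \ref{Lker},
\begin{equation}\label{lowT}
T(y_0-z)\ge cR^{-3/2}e^{-Cz^{2/3}}\qquad(z\ge0).
\end{equation}

(ii) The entropy flux and the density. We use the elementary inequality
\begin{equation}\label{elem}
f\log f\ge bf-e^b\qquad(b\in\R).
\end{equation}
With $b=-|v|$, it shows that the velocities $v_1<0$ contribute at most $C$ to $\Psi[f(y_0)]$. For $v_1>0$, Jensen's inequality gives $f\log f\le\cS(G_U\log G_U)$. By \eqref{lowT}, $\log G_{U(y_0-z)}\le C(\log R+z^{2/3})$. Using \eqref{S} and \eqref{decay}, we get
\[
\Psi[f(y_0)]\le C+C\int_0^\infty\frac{\log R+z^{2/3}}{1+z^2}\,dz\le C\log R .
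\]
Since $\Psi[M_+]$ is bounded as $\tau\to0$, it follows that $\int_{y_0}^\infty D(f)\,dy\le C\log R$.

The choice $y_0=0$, $\varepsilon=1$ shows that $\cD\le C\log R$. Then \eqref{Rbound} reads $R^{1/2}\le C\log^2R$, so $R$ is bounded by a constant depending only on $\nu$. For a general $y_0$ as above, we conclude that
\begin{equation}\label{behind}
\int_{y_0}^\infty D(f)\,dy\le C,\qquad \Psi[f(y)]\le C\quad(y\ge y_0).
\end{equation}

(iii) A lower bound for $T$ behind $y_0$. We now know that $u=1/\rho\ge c$ on $\R$. Hence $G_U\le Ce^{-c|v|^2}$ for $v_1<0$, and the same bound holds for $f$. These velocities make a bounded contribution to $\Psi$.

Suppose that $T(y)$ is small. The ball $|v-ue|^2\le6T$ carries at least half of the mass, and $c\le v_1\le C$ on it. Apply \eqref{elem} with $b=\log(1/T)$ on this ball, and with $b=-|v|$ on the rest of $\{v_1>0\}$. We obtain $\Psi[f(y)]\ge c\log(1/T)-C$. In view of \eqref{behind},
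\begin{equation}\label{lowT2}
T(y)\ge c\qquad(y\ge y_0).
\end{equation}

(iv) Passage to the limit. By \eqref{lowT} and \eqref{lowT2} with $y_0=0$, Lemma \ref{Lcomp} applies to $f_n$. From now on, $f$ denotes a limit. It is positive and continuous, its fluxes are $(1,1,1)$, and $1\le\rho\le2$ for $y\le0$. It inherits the upper bounds of Lemmas \ref{Ltemp} and \ref{Lmom}. By \eqref{yen} and \eqref{RH}, the only Maxwellian with these fluxes has $(\rho,u,T)=(4,\frac14,\frac3{16})$. So \eqref{behind}, \eqref{lowT2} and Lemma \ref{Lend} give the limit at $+\infty$.

Suppose that $\rho(y_k)>1+\varepsilon$ along a sequence $y_k\to-\infty$. For each $k$ and all large $n$, the bounds \eqref{behind} and \eqref{lowT2} hold for $f_n$ with $y_0=y_k$, and their constants do not depend on $k$. Letting $n\to\infty$ and then $k\to\infty$, we find that $T\ge c$ on $\R$ and that $D_0(f)$ is integrable on $\R$. Lemma \ref{Lend} then gives $\rho(-\infty)=4$, a contradiction.

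Therefore $\rho\to1$ as $y\to-\infty$. By \eqref{yen}, $u\to1$ and $\int(s-1)^2g\,ds\to0$. Since $\int s^4g\,ds\le C$, we get $\int s^3g\,ds\to1$, and so
\[
2\int sh\,ds=E-\int s^3g\,ds\to0 .
\]
Also $\int|s-1|h\,ds\le C\int|s-1|g\,ds\to0$. Hence $\int h\,ds\to0$, and $\int|v-e|^2f\,dv\to0$.

(v) The precursor. If $\theta<\theta_*$, then $\gamma\ge ce^{-s^2/2\theta}$ on some interval. As in (i), Lemma \ref{Lker} gives
\[
\liminf_{y\to-\infty}|y|^{-2/3}\log T(y)\ge-a(\theta).
\]
For the opposite bound, fix $\theta>\theta_*$. We have $\int v_1|v-e|^2f\,dv=E-2P+j=0$, and therefore
\[
3\rho T\le\int|v-e|^2f\,dv=\int(1-2v_1)|v-e|^2f\,dv\le C\int_{s<1/2}(1+|s|)^3g\,ds .
\]
We claim that
\[
\gamma(y,s)\le CT(y)^2e^{-s^2/2\theta}\qquad(y\in\R,\ s<\tfrac12).
\]
If $T(y)$ is below a small fixed threshold, then $u=1-\rho T_1\ge\frac34$. So $(s-u)^2\ge c(1+s^2)$, and the claim follows from $\theta_1\le3T$. Otherwise $U(y)$ lies in a fixed compact subset of $\cP$, and the claim follows from $\theta_1\le\theta_*<\theta$.

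By \eqref{S}, we obtain $T\le Ck_\theta*T^2$ on $\R$. Lemmas \ref{Lker} and \ref{Lboot}, with $W(y)=\omega_a(y_-)$, show that $T(y)\le C/\omega_a(y)$ for $y\le0$ and every $0<a<a(\theta)$. Letting $\theta\to\theta_*$ in the two bounds finishes the proof. \qed

\end{document}
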